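# Finite-time blow-up for the inhomogeneous wave kinetic equation from Schwartz data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct nonnegative Schwartz data on $\mathbb R^3_x\times\mathbb R^3_v$ for which the wave kinetic equation of the cubic Schrödinger equation blows up in finite time. The spatial density becomes infinite at exactly one point, at the rate $(T-t)^{-1/2+o(1)}$. Hence the known small-data global existence theorems for this equation and its hierarchy do not extend to large data. The singularity comes from an infinite chain of four-wave amplifiers, each of which creates beams that drive later ones.

## 1. Introduction

We study
$$
\partial_tf+v\cdot\nabla_xf=\mathcal C[f]:=\int\big(f_1f_2f_3+ff_2f_3-ff_1f_2-ff_1f_3\big)\,d\mu_v ,\qquad x,v\in\mathbb R^3, \tag{1.1}
$$
where $f_i=f(t,x,v_i)$ and
$$
d\mu_v=\delta(v+v_1-v_2-v_3)\,\delta(|v|^2+|v_1|^2-|v_2|^2-|v_3|^2)\,dv_1dv_2dv_3 .
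$$
The spatial density is $\rho=\int f\,dv$.

### Previous results

For spatially localized data, global existence is known near vacuum. Ampatzoglou [1] treated exponentially decaying data. Ampatzoglou, Miller, Pavlović and Tasković [3] treated data for which $\sup\langle x\rangle^p\langle v\rangle^q|f_0|$ is small, with $p>1$ and $q>3$, and also the associated hierarchy. Ampatzoglou and Léger [2] proved dispersion and scattering for small data.

Blow-up is known for *spatially homogeneous, isotropic* solutions, by work of Escobedo and Velázquez [7, 8]. Staffilani and Tran [12] treated more general dispersion relations. These proofs rely on a monotonicity formula for radial functions, and transport destroys radial symmetry in $v$. As solutions of (1.1), the homogeneous examples have infinite mass and energy.

For other inhomogeneous collisional equations, singularities were recently constructed for the Landau equation [4] and the cut-off Boltzmann equation [10], both with very hard potentials. To my knowledge, it was open whether (1.1) is globally well posed for large localized data, even nonsmooth ones.

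### New results

**Theorem 1.** Let $0\le f_*\in C_c^\infty(\mathbb R^6)$, possibly zero. Let $\varepsilon>0$, $M\ge0$ and $1\le r<6$. There are $T\in(0,\varepsilon)$ and a Schwartz function $f_0\ge f_*$ with
$$\|\langle (x,v)\rangle^M(f_0-f_*)\|_{L^r}<\varepsilon$$
such that the solution of (1.1) with datum $f_0$ is nonnegative and Schwartz for $0\le t<T$, and has the following properties for every $\delta>0$.

1. As $t\uparrow T$,
$$\|f(t)\|_{L^\infty}=(T-t)^{-1/2+o(1)},\qquad \sup_{|x|\le\delta}\rho(t,x)=(T-t)^{-1/2+o(1)} .$$
Moreover, $\|f(t)\|_{L^{r'}}\to\infty$ for every $r'>6$.
2. Both $f$ and $\rho$ are bounded on $\{0\le t<T,\ |x|\ge\delta\}$.

Thus every nonnegative smooth compactly supported datum can be made to blow up arbitrarily soon by adding arbitrarily little mass and energy.

**Corollary 2.** There is a Schwartz probability density $f_0$ for which the wave kinetic hierarchy of [3], with the admissible datum $(f_0^{\otimes k})_{k\ge1}$, has no global mild $\mu$-solution, for any $p>1$, $q>3$ and $\mu\in\mathbb R$.

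We do not claim that this blow-up is stable, or that $f_0$ can be taken compactly supported.

### The mechanism

Through the term $ff_2f_3$, two beams with velocities $p,q$ amplify waves of velocity $z$ when $p-z\perp q-z$. We focus both beams on a point that moves with velocity $z$. The waves in the beams cross the focus quickly and barely interact. A wave of velocity $z$ stays in the focus and is multiplied by a huge factor.

Stage $n$ uses beams of velocities $z_{n-1}$ and $z_{n-3}$ to amplify two seeds of velocity $z_n$. These seeds become beams for stages $n+1$ and $n+3$. In the initial datum they have size about $\exp(-n^{13/5})$ and vary on scales $\exp(-Cn^{5/2})$, so their sum is smooth.

The main difficulty is that an amplifier also multiplies whatever earlier collisions have deposited at velocity $z_n$. In Section 3 we choose the $z_n$ so that only very expensive sequences of collisions can reach $z_n$ prematurely.

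Several ideas have antecedents. Generations of resonant rectangles appear in Colliander–Keel–Staffilani–Takaoka–Tao [5], and generic choices that limit resonances appear in Procesi–Procesi [11]. Blow-up by successive amplification of small layers was developed for fluids by Córdoba and Martínez-Zoroa [6]. Amplification in a moving focus is used in laser physics [13]. No theorem from these works is used below.

## 2. Preliminaries

We write $v=(\bar v,v^{(3)})$ with $\bar v=(v^{(1)},v^{(2)})$. Constants $C,c>0$ do not depend on the stage $n$ or on the first stage $n_0$.

Put $y=x-tv$ and $D=\partial_t+v\cdot\nabla_x$. In the coordinates $(t,y,v)$ we have $D=\partial_t$. A *line* is a pair $(y,v)$. All time integrals are taken along lines, and $\nabla$ means $\nabla_{y,v}$.

The measure $\mu_v$ is carried by rectangles:
$$
v_2=v+a,\quad v_3=v+b,\quad v_1=v+a+b,\qquad d\mu_v=\tfrac12\delta(a\cdot b)\,da\,db. \tag{2.1}
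$$
In particular $|v-v_l|=|v_i-v_j|$ whenever $\{i,j,l\}=\{1,2,3\}$. With $y_i=x-tv_i$ we also have $y=y_2+y_3-y_1$.

Write $\mathcal C[f]=G(f,f,f)+\Gamma(f,f)f$, where
$$
G(f,g,h)=\int f_1g_2h_3\,d\mu_v,\qquad \Gamma(f,g)=\int(f_2g_3-f_1g_2-f_1g_3)\,d\mu_v .
$$
These operators commute with translations in $(y,v)$, so $\nabla$ obeys the Leibniz rule on them. Set
$$\mathcal N(f,g)=\sum_{i\ne j}\int |f_i||g_j|\,d\mu_v\ \ge\ |\Gamma(f,g)| .$$

The next two lemmas are standard; compare [9].

**Lemma 3.** Let $q>2$, and let $B,B'$ be balls of radii $r,r'$. Uniformly in $v$,
$$
\mathcal N(\langle\cdot\rangle^{-q},\langle\cdot\rangle^{-q})\le C_q,\qquad \mathcal N(1_B,\langle\cdot\rangle^{-q})\le C_qr^2,\qquad \mathcal N(1_B,1_{B'})\le Cr^2r'^2 .
$$

*Proof.* By (2.1), $d\mu_v=\frac{dv_i}{2|v_i-v|}\,d\sigma(v_j)$, where $\sigma$ is surface measure on a sphere if $i=1$ and on a plane otherwise. Both factors give mass at most $Cr^2$ to any ball of radius $r$. Decompose $\langle\cdot\rangle^{-q}$ dyadically. ∎

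Since some $|v_i|$ is at least $|v|/3$,
$$
\prod_{i=1}^3\langle v_i\rangle^{-q}\le C_q\langle v\rangle^{-q}\sum_{i<j}\langle v_i\rangle^{-q}\langle v_j\rangle^{-q}. \tag{2.2}
$$

**Lemma 4.** For $p\ge0$ and $q>2$, equation (1.1) is locally well posed in the norm $\|f\|_{p,q}=\sup\langle y\rangle^p\langle v\rangle^q|f|$. Nonnegative Schwartz data stay nonnegative and Schwartz as long as $\|f\|_{0,4}$ is bounded.

*Proof.* By Lemma 3 and (2.2), $\mathcal C$ is a bounded cubic map in each of these norms, uniformly in $t$. So (1.1) is an ODE in the coordinates $(y,v)$. Putting the large weight on the factor with the largest $|v_i|$, or the largest $|y_i|$, gives
$$\|\mathcal C[f]\|_{0,q}\le C_q\|f\|_{0,4}^2\|f\|_{0,q},\qquad \|\mathcal C[f]\|_{p,4}\le C_p\|f\|_{0,4}^2\|f\|_{p,4}.$$
Hence all weights propagate. Derivatives then propagate by the Leibniz rule and induction. Finally,
$$G(f,f,f)\ge-C\|f\|_{0,4}^2\|f_-\|_{0,4}\langle v\rangle^{-4},$$
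so the negative part $f_-$ vanishes by Gronwall's lemma. ∎

## 3. Choice of the velocities

Identify $\mathbb C$ with the plane $v^{(3)}=0$. A dot denotes the Euclidean scalar product. Define $\zeta_*$ and $\beta_*$ by
$$1/\zeta_*=(-1+i\sqrt{13})/4,\qquad 1/\beta_*=1-i\sqrt{13}/8 .$$
Then $|\zeta_*|^2=8/7$ and $\zeta_*=-\beta_*(1+1/\zeta_*)$. Also $\beta_*=\frac12(1+e^{i\phi_*})$ for some real $\phi_*$.

Set $z_0=0$, $z_1=1$, $z_2=1+\zeta_*$. Given angles $\phi_n$, define for $n\ge3$
$$
p_n=z_{n-1},\quad q_n=z_{n-3},\quad o_n=\tfrac12(p_n+q_n),\quad e_n=\tfrac12e^{i\phi_n}(q_n-p_n),
$$
$$
z_n=o_n+e_n,\qquad z_n'=o_n-e_n .
$$
The points $z_n,p_n,z_n',q_n$ form a rectangle. Let $\Lambda_n$ be the set of all $z_m,z_m'$ with $m\le n$, and let $R_n=|z_n-z_{n-1}|$.

The ratios $\zeta_n=(z_n-z_{n-1})/(z_{n-1}-z_{n-2})$ satisfy
$$\zeta_n=-\tfrac12(1+e^{i\phi_n})(1+1/\zeta_{n-1}).$$
For $\phi_n=\phi_*$ the fixed point $\zeta_*$ is attracting, because $|\beta_*/\zeta_*^2|<1$. We restrict all $\phi_n$ to a fixed small interval around $\phi_*$. Then $\zeta_n$ stays near $\zeta_*$, so
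$$
1.05\le R_n/R_{n-1}\le1.1,\quad |\zeta_n-1|\ge1,\quad |e_n|\asymp|z_n-q_n|\asymp R_n,\quad \Lambda_n\subset B(0,CR_n). \tag{3.1}
$$

A **collision tree** is a finite rooted tree in which each node carries a velocity $v\in\mathbb R^3$, subject to the following rules.

- Each leaf has a label $m\ge1$. Its *defect* is $|v-z_m|$.
- Each other node has three ordered children, whose velocities satisfy $(v_2-v_1)\cdot(v_3-v_1)=0$. Its *defect* is $|v-(v_2+v_3-v_1)|$.

Given a price $c_m$ for each label $m$, the *cost* of a tree is the sum of all its defects and the prices of all its leaves.

**Proposition 5.** The angles can be chosen so that the following hold for all large $n$.

(a) $\operatorname{dist}(\{z_n,z_n'\},\Lambda_{n-1})\ge n^{-C}R_n$.

(b) With prices $c_m=m^{3/2}/10$, every collision tree with all labels less than $n$ and root velocity $z_n$ or $z_n'$ costs more than $2n^{13/5}$.

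We take the $\phi_n$ independent and uniform in their interval, and show that (a) and (b) hold almost surely.

### 3.1. An anti-concentration estimate

Let $\mathcal F_j$ be generated by the angles up to $\phi_j$. If $A\in\mathbb R$ and $V\in\mathbb C$ are $\mathcal F_{j-1}$-measurable, then
$$
\mathbb E\big[\,|A+e_j\cdot V|^{-1/3}\mid\mathcal F_{j-1}\big]\le C(|A|+R_{j-1}|V|)^{-1/3}. \tag{3.2}
$$
Indeed, $|A+B\cos\phi|\le\epsilon(|A|+|B|)$ only on a set of angles of measure $O(\sqrt\epsilon)$.

We also regard $z_1,z_2,\dots$ as independent symbols, with $z_0=0$ and $z_l'=z_{l-1}+z_{l-3}-z_l$. The *degree* of a formal linear combination is the largest index occurring in it. Let $L_m$ be the group of integer combinations of degree at most $m$. Degrees and congruences refer to formal sums, which are not random. Lengths and scalar products refer to their values in $\mathbb C$.

Let $Z$ have coefficients in $\frac12\mathbb Z$ and degree $j\ge3$, and let $\omega$ be an $\mathcal F_{j-1}$-measurable unit vector. Then (3.2) gives
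$$
\mathbb E\big[(R_j/|Z\cdot\omega|)^{1/3}\mid\mathcal F_{j-1}\big]\le C. \tag{3.3}
$$
Part (a) follows from (3.3), Markov's inequality and the Borel–Cantelli lemma.

For $m\ge3$ put
$$\mathcal S_m=L_{m+1}\cup\bigcup_{l\ge m+2}\big(\{z_l,z_l'\}+L_m\big).$$
An **$m$-exit** is a triple $(u_1,u_2,u_3)\in\mathcal S_m^3$ with $u_2+u_3-u_1\notin\mathcal S_m$. For an exit we write $X=u_2-u_1$ and $Y=u_3-u_1$. We order $u_2,u_3$ so that $j:=\deg X\le l:=\deg Y$.

**Lemma 6.** Every $m$-exit satisfies $j>m$ and
$$\mathbb E\big[(R_jR_l/|X\cdot Y|)^{1/3}\mid\mathcal F_m\big]\le C .$$
If $j<l$, then $Y\in\{z_l,z_l'\}+L_j$.

*Proof.* Write $\equiv$ for equality up to terms of degree at most $m$. Since $\mathcal S_m+L_m=\mathcal S_m$ and $u_3+X\notin\mathcal S_m$, we have $j>m$.

Two elements of $\mathcal S_m$ with the same degree $\ge m+2$ and the same leading coefficient are congruent. It follows that $l=\max_i\deg u_i\ge m+2$. For the same reason $u_1,u_2\in L_j$, which gives the last assertion.

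Drop the index $l$ from $p_l,q_l,o_l,e_l$. We need the following observation.

$(*)$ *If $u,u'\in\mathcal S_m$ have degrees less than $l$ and $u+u'\not\equiv p+q$, then $\deg(u+u'-p-q)\ge l-3$.*

This is immediate if $l\le m+4$. Suppose that $l\ge m+5$ and that the degree is less than $l-3$. The coefficient of $z_{l-1}$ forces one of $u,u'$ to be congruent to $p$. The other then has leading term $z_{l-3}$, so it is congruent to $q$. This proves $(*)$.

Write $X=X_0+ae$ and $Y=Y_0+be$, with $X_0,Y_0$ of degree less than $l$. Then
$$X\cdot Y=A+e\cdot V,\qquad A=X_0\cdot Y_0+\tfrac{ab}4|p-q|^2,\qquad V=aY_0+bX_0 .$$
Consider the coefficients of $z_l$ in $(u_1,u_2,u_3)$. Up to exchanging $z_l$ with $z_l'$ and $u_2$ with $u_3$, the possibilities are as follows.

1. $(0,0,1)$. Here $V=X$ has degree $j$. This is the only case with $j<l$.
2. $(0,1,1)$ or $(1,-1,0)$. Here $V\equiv p+q-2u_1$ or $V\equiv p+q-2u_3$, respectively. The coefficient of $z_{l-1}$ is odd, so $\deg V=l-1$.
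3. $(1,0,0)$. Here $V\equiv p+q-u_2-u_3$. If $V\equiv0$, then $u_2+u_3-u_1\equiv z_l'$, which is excluded. So $\deg V>m$, and $\deg V\ge l-3$ by $(*)$.
4. $(1,-1,-1)$. Here $X_0,Y_0\in L_m$. Hence $A=A'+e_{l-1}\cdot V'$, where $A'$ is $\mathcal F_{l-2}$-measurable and $V'=z_{l-2}-2z_{l-3}+z_{l-4}$. By (3.1), $|V'|\ge cR_l$.
5. $(0,1,-1)$. Here, for some $\xi,\xi'\in\frac12L_m$,
$$A=(p+\xi-u_1)\cdot(q+\xi-u_1)-|\xi'|^2 .$$
Since $p+q-u_1\notin\mathcal S_m$, we have $l\ge m+3$ and $u_1\not\equiv p,q$. Again $A=A'+e_{l-1}\cdot V'$. If $\deg u_1<l-1$, then $V'\equiv q-u_1$; its degree exceeds $m$ and is at least $l-3$, by $(*)$. Otherwise $u_1\equiv z_{l-1}'$, and $V'\equiv2(q-o_{l-1})$ has degree $l-2>m$.

In cases 1–3, apply (3.2) in $\phi_l$ and then (3.3) to $V$. In cases 4 and 5, apply (3.2) in $\phi_l$ and in $\phi_{l-1}$. Then use the lower bound on $|V'|$ in case 4, and (3.3) in case 5. ∎

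### 3.2. Proof of Proposition 5(b)

**Step 1: a cheap tree produces many exits.** Suppose that a tree violates (b). It has at most $n^3$ leaves. At most $Cn^{11/10}$ of them have label greater than $n/2$; call these *high*.

Give each node a formal value. A high leaf with label $m$ has value $z_m$, every other leaf has value $0$, and an inner node has value $u_2+u_3-u_1$ in terms of its children. Each node's velocity differs from its value by at most $Cn^3R_{\lfloor n/2\rfloor}$.

Let $0.6n\le m\le0.9n$. All leaf values lie in $\mathcal S_m$. The root value does not, since otherwise the root velocity would be within $Cn^3R_m$ of $\Lambda_{n-1}$, contrary to (a). So the children of some node form an $m$-exit, whose data we denote by $X_m,Y_m,j(m),l(m)$. The actual velocities form a right angle, so
$$
|X_m\cdot Y_m|\le n^CR_{\lfloor n/2\rfloor}R_{l(m)}\qquad(0.6n\le m\le0.9n). \tag{3.4}
$$

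We count the lists of exits that can arise. If exactly one child of a node has high leaves in its subtree, the value of the node is plus or minus the value of that child. Nodes with at least two such children are fewer than the high leaves. Thus, up to sign, all values are generated from $0$ and the $z_m$ by $O(n^{11/10})$ operations $u_2+u_3-u_1$. It follows that the list of exits belongs to a deterministic family of size at most $\exp(n^{6/5})$.

**Step 2: localization of $j(m)$.** Delete all terms of index at most $m$ from an $m$-exit. The result is an $m$-exit with the same $j$ and $l$. There are only $n^C$ such truncated exits with degree less than $n$ and coefficients at most $n^3$ in size.

By Lemma 6 and Borel–Cantelli, almost surely all of them satisfy $|X\cdot Y|\ge n^{-C}R_jR_l$ for large $n$. Truncation changes $X\cdot Y$ by at most $n^CR_mR_l$. Hence (3.4) forces
$$
m<j(m)\le m+C\log n. \tag{3.5}
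$$

**Step 3: probability of one list.** Fix a formal list satisfying (3.5). We bound the probability that (3.4) holds together with (a) for all indices in $[n/2,n]$. Divide $[0.6n,0.9n]$ into blocks of length $J=\lfloor n^{2/3}\rfloor$, discarding an incomplete block.

*Case I: every block contains an $m$ with $l(m)\le m+2J$.* Taking every third block gives $cn^{1/3}$ disjoint intervals $(m,l(m)]$. For each of them, the inequality (3.4) is $\mathcal F_{l(m)}$-measurable. By Lemma 6, its probability given $\mathcal F_m$ is at most $e^{-cn}$. The total probability is at most $\exp(-cn^{4/3})$.

*Case II: in some block, $l(m)>m+2J$ for every $m$.* By (3.5), we can select $cJ/\log n$ indices $m$ in this block along which $j(m)$ is strictly increasing. All these $j(m)$ are smaller than all these $l(m)$.

By Lemma 6, $Y_m\in s_m+L_{j(m)}$ with $s_m\in\{z_{l(m)},z'_{l(m)}\}$. By (a), $|s_m|\ge n^{-C}R_{l(m)}$. So (3.4) implies
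$$|X_m\cdot s_m|\le\epsilon^2R_{j(m)}|s_m|,\qquad \epsilon=e^{-cJ}.$$
Thus either $|X_m|\le\epsilon R_{j(m)}$, or $X_m$ is within angle $C\epsilon$ of being perpendicular to $s_m$. Assign to each selected $m$ the first of the following alternatives that applies.

- (α) $|X_m|\le\epsilon R_{j(m)}$.
- (β) $s_m=s_{m'}$ for an earlier selected $m'$ not of type (α). Then $X_m$ lies within $n^C\epsilon R_{j(m)}$ of the line $\mathbb RX_{m'}$.
- (γ) Neither applies. Then $s_m$ lies within $C\epsilon R_{l(m)}$ of the line $X_m^\perp$.

Say that the inequality in (α) or (β) has level $j(m)$, and that the one in (γ) has level $l(m)$. An inequality of level $i$ is $\mathcal F_i$-measurable. By (3.3), its probability given $\mathcal F_{i-1}$ is at most $n^C\epsilon^{1/3}$.

Each level occurs at most twice, and there are at most $n^J$ choices of the alternatives and of the indices $m'$. The total probability is therefore at most $\exp(-cJ^2/\log n)$.

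In both cases the probability is at most $\exp(-cn^{4/3}/\log n)$. This remains summable after multiplication by $\exp(n^{6/5})$. The Borel–Cantelli lemma completes the proof. ∎

From now on the velocities are fixed.

## 4. One amplifier

Define
$$
w_n=e^{-n^{3/2}},\quad \theta_n=w_n^{40},\quad \tau_n=(\theta_1\cdots\theta_n)^2,\quad a_n=\tau_n^{-1/2},\quad \lambda_n=w_n^3\tau_n,\quad S_n=n^{13/5}.
$$
The blow-up time will be $0$. Stage $n$ occupies the interval
$$I_n=[-\sigma_n,-\sigma_{n+1}],\qquad \sigma_n=\tau_n/\theta_n=\theta_n\tau_{n-1}.$$
We take $n$ large, and repeatedly use
$$n^CR_n^C=w_n^{-o(1)},\qquad w_{n+1}/w_n\le e^{-\sqrt n},\qquad \log(1/\tau_n)\asymp n^{5/2}\ll S_n .$$
Within stage $n$ we abbreviate
$$
w=w_n,\quad N=n^3,\quad K=n^{100},\quad h=Kw^2,\quad k=K^2w^2,\quad \ell=K^{-10}w^2 .
$$

### 4.1. The beams

Introduce normalized variables by
$$t=\tau_nt',\quad v=z_n+R_nO_nv',\quad y=R_n\tau_nO_ny',\quad f=R_n^{-2}a_nf' .$$
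Here $O_n$ is an orthogonal map fixing the vertical axis, chosen so that $p_n$ and $q_n$ become $p=(1,0,0)$ and $q=(0,b,0)$, with $b\asymp1$. This change of variables preserves (1.1) and the integrals $\int\mathcal N\,dt$ and $\int\Gamma\,dt$. We drop the primes when working in these variables.

Fix an even smooth function $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$. In normalized variables, with $\alpha=v-p$ and $\tilde\alpha=v-q$, let $F=F^p+F^q$, where
$$
\begin{aligned}
F^p&=A\,\chi\Big(\frac{\bar y\times\bar v}{\ell}\Big)\chi\Big(\frac{y^{(3)}}{8w}\Big)\,\chi\big(y^{(1)}\big)\,\chi\Big(\frac{\alpha^{(1)}}k\Big)\chi\Big(\frac{b\alpha^{(2)}}{4h}\Big)\chi\Big(\frac{\alpha^{(3)}}w\Big),\\
F^q&=A\,\chi\Big(\frac{\bar y\times\bar v}{\ell}\Big)\chi\Big(\frac{y^{(3)}}{8w}\Big)\,\chi\Big(\frac{y^{(2)}}b\Big)\chi\Big(\frac{\tilde\alpha^{(1)}}h\Big)\chi\Big(\frac{\tilde\alpha^{(2)}}{k}\Big)\chi\Big(\frac{\tilde\alpha^{(3)}}w\Big).
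\end{aligned}
$$
Both solve free transport. Since $\bar y\times\bar v=\bar x\times\bar v$, both are focused on the axis $\bar x=0$.

In the original variables, define the growth rate
$$\gamma_n(t)=\gamma_*\tau_n^{-1}\chi(t/\tau_n)^2\,1_{I_n}(t),\qquad \gamma_*=b^{-1}\Big(\int\chi\Big)^5A^2k^2hw^2 .$$
We choose $A$ so that $\int\gamma_n=S_n$. Thus $\gamma_*\asymp S_n$ and $A^2k^4\asymp S_nK^3$.

Write $F_n$ for $F$ in the original variables, and $A_n=R_n^{-2}a_nA$ for its amplitude. Then
$$
a_n\le A_n\le w^{-4}a_n,\qquad \lambda_n|\nabla F_n|\le A_n,\qquad |\nabla^dF_n|\le C_dA_n\lambda_n^{-d}. \tag{4.1}
$$

To describe corrections to the beams, define in normalized variables
$$
\Theta=\frac{\operatorname{dist}(\bar v,\{\bar p,\bar q\})}k+\frac{|v^{(3)}|}w+|\bar y|+\frac{|y^{(3)}|}w+\frac{|\bar y\times\bar v|}{\ell}.
$$
Let $E=\{\Theta\le N\}=E^p\cup E^q$, split according to the velocity. On the support of $F$ we have $\Theta\le C$.

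If all three inputs of a collision lie in $E$, then
$$
\Theta(y,v)\le\sum_{i=1}^3\Theta(y_i,v_i). \tag{4.2}
$$
Indeed, the right angle at $v_1$ forces $v_1$ to lie in the same beam as $v_2$ or $v_3$, which handles the first term of $\Theta$. The other terms are norms of affine functions of $v$ at fixed $(t,x)$.

On $I_n$ we use the pointwise, submultiplicative quantity
$$[\phi]=|\phi|+\lambda_{n+1}|\nabla\phi| ,$$
with the gradient taken in the original variables. Call $H=F_n+u$ **admissible** if
$$[u]\le K^{-5}A_ne^{-\Theta}1_E .$$
Put $U=2K^{-5}A_n1_E$ and $\widehat H=F_n+U=\widehat H^p+\widehat H^q$. For admissible $H$,
$$
|u|+\lambda_{n+1}|\nabla H|\le U,\qquad [H]\le\widehat H\le2A_n1_E,\qquad [H]\le CA_ne^{-\Theta}. \tag{4.3}
$$

### 4.2. Interaction rates

In normalized variables, call a line **slow** if $|v|\le\sqrt w$. Call it **aimed** if $|\bar v|,|y|\le\ell/N$ and $|v^{(3)}|\le w/N$.

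Since $w_{n+1}/w_n\le e^{-\sqrt n}$, all lines of $E^p_{n+1}$ and $E^q_{n+3}$ are aimed at stage $n$.

**Lemma 7.** The following hold for integrals over $I_n$ along a line.

(a) If $\Theta\le3N$ on the line, then $\int A_n^2\,\mathcal N(1_E,1_E)\,dt\le K^{-8}$.

(b) On every line,
$$\int\big(\mathcal N(\widehat H^p,\widehat H^p)+\mathcal N(\widehat H^q,\widehat H^q)+\mathcal N(U,\widehat H)\big)dt\le K^{-1/2}.$$

(c) The integral $\int\mathcal N(\widehat H^p,\widehat H^q)\,dt$ is at most $K^4$ on every line, and at most $w^{2/5}$ if the line is not slow.

(d) On a slow line, two inputs can lie in different beams only if they are $v_2$ and $v_3$. There the function $P=\Gamma(F_n^p,F_n^q)+\Gamma(F_n^q,F_n^p)$ satisfies $\int(P-\gamma_n)_+\,dt\le w^{2/5}$. On an aimed line, $\int|P-\gamma_n|\,dt\le w^{2/5}$.

*Proof.* We work in normalized variables. We first show that, for all $v$,
$$
A^2\mathcal N(1_E,1_E)\le K^{7/2}\xi^{3/2},\qquad \xi=\min\{1,\ell/(k|\bar x|)\}. \tag{4.4}
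$$
At fixed $(t,x)$, the velocities of $E$ lie in $\Delta\times[-Nw,Nw]$. Here $\Delta$ is the intersection of a strip of width $2N\ell/|\bar x|$ with the union of two discs of radius $Nk$. So $|\Delta|\le CN^2k^2\xi$.

For any pair of inputs, write the resonance as $a\cdot a'=0$, where $a,a'$ are the sides of the rectangle as in (2.1). Integrate first in the two vertical components. If $|v^{(3)}|\ge2Nw$, then $|a^{(3)}|\ge Nw$ and the result is at most $2$. Otherwise $|a^{(3)}|,|a'^{(3)}|\le1$ and the result is at most $2\log_+(1/|\bar a\cdot\bar a'|)$.

The horizontal variables range over a set of measure $|\Delta|^2$. Its subset $\{|\bar a\cdot\bar a'|\le\epsilon\}$ has measure at most $C\epsilon$, because $|\bar a|^{-1}$ is locally integrable in the plane. Hence
$$\mathcal N(1_E,1_E)\le C|\Delta|^2\log(1/|\Delta|)\le CN^5k^4\xi^{3/2},$$
which gives (4.4).

Let $c_0=\frac14\min(1,b)$. If $|\bar v|\ge c_0$, then $\int\xi^{3/2}dt\le C\ell/k=CK^{-12}$. This proves (a), and also (b) for such lines.

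Where $E$ is occupied and $|t|\ge CN$, we have $|\bar x|\ge c|t|$. By (4.4), those times contribute at most $CK^{-14}$ on any line. We may therefore assume $|t|\le CN$. Then (4.4) gives the first claim in (c), and also $\int\mathcal N(U,\widehat H)\,dt\le CNK^{-3/2}$.

To finish (b), let $|\bar v|\le c_0$. The inputs $v_2,v_3$ cannot both lie in $E^p$, since $|v-v_2|\le|v_2-v_3|$. For the pair $v_1,v_2$, integrate $\delta((v_2-v)\cdot(v_1-v_2))$ in $v_1^{(1)}$, whose coefficient is at least $1/2$. This gives
$$
\mathcal N(\widehat H^p,\widehat H^p)\le C\Big(\int\widehat H^pdv\Big)\Big(\int\sup_{v^{(1)}}\widehat H^p\,dv^{(2)}dv^{(3)}\Big)\le C(Akhw)(Ahw)\le CS_n/K .
$$
The other beam is treated in the same way, using the second coordinate. Integration over $|t|\le CN$ proves (b).

If both beams are present at $(t,x)$, the two constraints on $\bar x\times\bar v$ give $|\bar x|\le CN\ell$. Then $|t|\le CN$ and $|x^{(3)}|\le CN^2w$. A line that is not slow spends time at most $CN^2\sqrt w$ in this region. Together with (4.4), this proves (c).

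The first claim in (d) holds because the only right angle of the triangle $0,p,q$ is at $0$. So on a slow line
$$
P=\iint F^p(t,x,p+\alpha)\,F^q(t,x,q+\tilde\alpha)\,\delta\big((p+\alpha-v)\cdot(q+\tilde\alpha-v)\big)\,d\alpha\,d\tilde\alpha .
$$
On the support of the integrand, $|\bar x|\le C\ell$ and $|t|\le3$. There the factors $\chi(y^{(1)})$ in $F^p$ and $\chi(y^{(2)}/b)$ in $F^q$ both equal $\chi(t)+O(k)$.

Integrating the delta function in $\alpha^{(2)}$ gives the factor $(1+O(\sqrt w))/b$. Bound the cutoffs in $\alpha^{(2)}$, $\bar y\times\bar v$ and $y^{(3)}$ by $1$, and integrate in the five remaining variables. We obtain
$$P\le\gamma_*\big(\chi(t)^2+C\sqrt w\,1_{|t|\le3}\big).$$

On an aimed line with $|t|\le3$, the cutoffs just discarded all equal $1$. Indeed, both inputs satisfy $|\bar y\times\bar v|\le\ell$ and $|y^{(3)}|\le8w$. Also, since $w^2,\ell\ll h$, the resonance condition gives $|b\alpha^{(2)}|\le3h$. So the matching lower bound holds, and (d) follows. ∎

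## 5. The cascade

Fix a large $n_0$ and let $t_0=-\sigma_{n_0}$. Put $\gamma_m=0$ for $m<n_0$, and set
$$\Sigma_m(t)=\int_t^0\gamma_m .$$
In this section $o(1)$ means a quantity that tends to zero as $n_0\to\infty$, uniformly in $n\ge n_0$.

### 5.1. A barrier for the remainder

Let $\Xi_t(v)$ be the infimum of the costs of collision trees with root velocity $v$, at the prices
$$c_m(t)=m^{3/2}/10+\Sigma_m(t).$$
By definition, $\Xi_t$ is nonnegative, $1$-Lipschitz in $v$ and nonincreasing in $t$. It satisfies $\Xi_t(z_m)\le c_m(t)$. Joining three trees shows that $\Xi_t(v)\le\sum_i\Xi_t(v_i)$ for every collision.

The key property is
$$
\Xi_t(z_n)=c_n(t)\le\Xi_t(z_n')\qquad(t\in I_n). \tag{5.1}
$$
Indeed, a tree with a label $m\ge n$ costs at least $c_m(t)\ge c_n(t)$. Any other tree with root $z_n$ or $z_n'$ costs more than $2S_n\ge c_n(t)$, by Proposition 5(b).

On $I_n$ define
$$
W_n=\omega_n\langle v\rangle^{-4}e^{-\Xi_t(v)}\kappa_n(v)\Pi_n(y),\qquad \omega_n=w_n^{-5}a_{n-1},
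$$
where
$$
\kappa_n(v)=1+w_n^{-1/50}(2-|v-z_n|)_+,\qquad \Pi_n(y)=\prod_{i<n}\max\{\theta_i^{9/10},e^{-a_i|y|}\}.
$$
The factor $\Pi_n$ serves only to localize the singularity. It satisfies $\Pi_n(y\pm y')\ge\Pi_n(y)\Pi_n(y')$.

The barrier has three properties.

**(W1)** For every collision, by subadditivity and (2.2),
$$\prod_{i=1}^3W_n(t,y_i,v_i)\le w_n^{-1}\omega_n^2\,W_n(t,y,v)\sum_{i<j}\langle v_i\rangle^{-4}\langle v_j\rangle^{-4}.$$

**(W2)** Let $j\ge n-1$. A line with $\Theta_j\le3j^3$ has $|y|\le w_j^{-1/2}\tau_j$, and $|v-z_m|\le1/2$ for $m=j-1$ or $m=j-3$. On such a line,
$$\Pi_n\ge e^{-1},\qquad W_n\ge w_j^{1/9}\omega_ne^{-\Sigma_m(t)} .$$

**(W3)** $W_n$ is nondecreasing along every line. On a slow line we have $|v-z_n|\le1/2$, so (5.1) gives
$$W_n(t)\ge e^{-1}W_n(s)\exp\int_s^t\gamma_n\qquad(s\le t).$$

### 5.2. The fixed-point map

On $I_n$ we seek the solution in the form
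$$
f=g_n+H_n+\sum_{j>n}B_j . \tag{5.2}
$$
Here $H_n$ is the active pair of beams, $B_j$ is the seed of a future pair, and $g_n$ is the remainder. The function $B_j$ is defined for $t_0\le t\le-\sigma_j$.

Let $\mathcal K_0$ be the convex set of all families $(g_n,H_n,B_{n+1})_{n\ge n_0}$ of continuous functions, with continuous gradients, such that each $H_n$ is admissible and
$$
[g_n]\le W_n,\qquad |B_j|+\lambda_j|\nabla B_j|\le3A_j\big(e^{-\Sigma_{j-1}}1_{E_j^p}+e^{-\Sigma_{j-3}}1_{E_j^q}\big). \tag{5.3}
$$
Since $S_{j-3}\gg\log(1/\tau_j)$, the series (5.2) converges, and $[f]\le C_n\langle v\rangle^{-4}$ on $I_n$.

Given such a family, put $\Gamma=\Gamma(f,f)$ and
$$\Psi_j(y,v)=\int_{t_0}^{-\sigma_j}\Gamma\,dt .$$
Let $\widetilde\Psi_j$ be the convolution of $\Psi_j$ with a standard mollifier of radius $w_j\lambda_j$.

Fix a smooth cutoff $\eta_n(y,v)$, supported in $E_n$ and equal to $1$ on $\{\Theta_n\le N-1\}$, with $[\eta_n]\le2$. Define a new family by
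$$
\begin{aligned}
B_j^*(t)&=F_j\exp\Big(\int_{t_0}^t\Gamma-\widetilde\Psi_j\Big),\\
DH_n^*&=\Gamma H_n^*+\eta_nG(H_n,H_n,H_n),\\
Dg_n^*&=\Gamma g_n^*+G(f,f,f)-\eta_nG(H_n,H_n,H_n).
\end{aligned} \tag{5.4}
$$
At $t=-\sigma_n$ we prescribe
$$H_n^*=B_n^*,\qquad g_n^*=g_{n-1}+H_{n-1}.$$
For $n=n_0$ these conditions are replaced by $H_{n_0}^*(t_0)=F_{n_0}$ and $g_{n_0}^*(t_0,x,v)=f_*(x,v)$.

At a fixed point, $f$ is continuous across the stages and solves (1.1). The factor $e^{-\widetilde\Psi_j}$ tunes each seed so that it is almost exactly $F_j$ when it is needed.

**Proposition 8.** If $n_0$ is large, the map (5.4) sends $\mathcal K_0$ into itself.

### 5.3. Interactions between different scales

On $I_n$ write $f^{n-1}=g_n$, $f^n=H_n$, and $f^j=B_j$ for $j>n$. Expand $G(f,f,f)$ using (5.2). Let $G_{\rm far}$ be the sum of all terms other than $G(H_n,H_n,H_n)$ and the three permutations of $G(g_n,H_n,H_n)$.

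**Lemma 9.** Along every line,
$$\int_{I_n}\frac{[G_{\rm far}]}{W_n}\,dt+\int_{I_n}[\Gamma-\Gamma(H_n,H_n)]\,dt\le w_n .$$

*Proof.* By (4.1), (4.3), (5.3) and (W2),
$$|f^j|+\lambda_{\max(j,n+1)}|\nabla f^j|\le w_j^{-5}\frac{a_j}{a_{n-1}}W_n\qquad(j\ge n-1).$$
For $j\ge n$, the function $f^j(t,x,\cdot)$ is supported in a ball of radius $w_j^{-1/2}\tau_j/|t|$. Put $\epsilon_j=\min(1,\tau_j^2/t^2)$, and note that $\epsilon_{n-1}=1$ on $I_n$.

Consider a term with indices $i\le j\le l$, in any order, with $(j,l)\ne(n,n)$. Let $w_*=w_{\max(l,n)}$. Apply (W1), and then Lemma 3 to the inputs with indices $j$ and $l$, discarding any ball of radius greater than $1$. A derivative falls on only one factor. So the contribution of this term is at most $Cw_*^{-31}Q$, where
$$
Q=\frac{\tau_{n+1}}{\tau_{\max(l,n+1)}}\cdot\frac{a_ia_ja_l}{a_{n-1}}\int_{I_n}\epsilon_j\epsilon_l\,dt .
$$
There are three cases.

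- If $l=n-1$, then $Q\le a_{n-1}^2\sigma_n=\theta_n$.
- If $l=n$, then $i=j=n-1$, and $Q\le2a_{n-1}a_n\tau_n=2\theta_n$.
- If $l>n$, use $t^2\ge\sigma_{n+1}^2=\tau_n\tau_{n+1}$. This gives $a_ia_j\epsilon_j\le a_j^2\epsilon_j\le1/\tau_n$ for every $j$. Hence
$$
Q\le\frac{\tau_{n+1}}{\tau_l}\cdot\frac{\tau_{n-1}^{1/2}}{\tau_n}\cdot\frac{\tau_l^{3/2}}{\sigma_{n+1}}=\frac{\theta_{n+1}}{\theta_n}\Big(\frac{\tau_l}{\tau_n}\Big)^{1/2}\le\theta_l .
$$

Each term is thus at most $Cw_*^9$. Since $W_n\le3w_n^{-1/50}\omega_n\langle v\rangle^{-4}$, the term $\Gamma(f^j,f^l)$ obeys the same bound, with $i=n-1$. Finally, $C\sum_{l\ge n}l^2w_l^9\le w_n$. ∎

Combining Lemmas 7 and 9 with (4.3), we obtain the following bounds for integrals over $I_n$:
$$
\begin{aligned}
\lambda_{n+1}\textstyle\int|\nabla\Gamma|&\le CK^{-1/2}&&\text{on every line},\\
\textstyle\int|\Gamma|&\le CK^{-1/2}&&\text{on lines that are not slow},\\
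\textstyle\int(\Gamma-\gamma_n)_+&\le CK^{-1/2}&&\text{on slow lines},\\
\textstyle\int|\Gamma-\gamma_n|&\le CK^{-1/2}&&\text{on aimed lines},\\
\textstyle\int[\Gamma]&\le CK^{-8}&&\text{on lines of }E_n .
\end{aligned} \tag{5.5}
$$
Since $K=n^{100}$, the sum of these errors over $n\ge n_0$ is $o(1)$.

### 5.4. Proof of Proposition 8

**The seeds.** The first bound in (5.5) gives $\lambda_j\int_{t_0}^{-\sigma_j}|\nabla\Gamma|=o(1)$. Therefore
$$
\lambda_j\big(|\nabla\Psi_j|+|\nabla\widetilde\Psi_j|\big)=o(1),\qquad|\Psi_j-\widetilde\Psi_j|\le w_j . \tag{5.6}
$$
Consider a line of $E_j$ with velocity near $z_m$, where $m\in\{j-1,j-3\}$. If $m\ge n_0$, the line is aimed at stage $m$. By Proposition 5(a), it is not slow at any other stage. Hence
$$
\int_{t_0}^t\Gamma-\widetilde\Psi_j=-\Sigma_m(t)+o(1)\qquad(t_0\le t\le-\sigma_j). \tag{5.7}
$$
Together with the gradient bounds and (4.1), this proves (5.3) for $B_j^*$.

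**The beams.** Duhamel's formula gives
$$
H_n^*=F_ne^{Z}+\int_{-\sigma_n}^te^{\int_s^t\Gamma}\,\eta_nG(H_n,H_n,H_n)\,ds,\qquad Z=\Psi_n-\widetilde\Psi_n+\int_{-\sigma_n}^t\Gamma .
$$
On $E_n$ we have $[Z]\le CK^{-8}$, by (5.5), (5.6) and $\lambda_{n+1}/\lambda_n\le w_n$. By (4.2) and (4.3),
$$
[G(H_n,H_n,H_n)]\le CA_n^3\,e^{-\Theta}1_{\Theta\le3N}\,\mathcal N(1_E,1_E). \tag{5.8}
$$
Lemma 7(a) now yields $[H_n^*-F_n]\le CK^{-8}A_ne^{-\Theta}1_E$. So $H_n^*$ is admissible.

**The remainder.** By (5.5) and (W3), on every line
$$\Big[\exp\int_s^t\Gamma\Big]\le C\,W_n(t)/W_n(s)\qquad(s\le t).$$
It therefore suffices to prove two things: that $[g_n^*]/W_n=o(1)$ at $t=-\sigma_n$, and that each source $\Phi$ in the last equation of (5.4) satisfies $\int_{I_n}[\Phi]/W_n\,dt=o(1)$.

*Initial value.* At $t=-\sigma_n$,
$$W_{n-1}/W_n\le3w_{n-1}^{-1/50}\theta_{n-1}^{1/10}=o(1).$$
Also $[H_{n-1}]\le2A_{n-1}1_{E_{n-1}}\le2w_n\omega_n1_{E_{n-1}}$, which is $o(1)W_n$ by (W2).

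For $n=n_0$, the bound $\Xi_t(v)\le\frac1{10}+|v-z_1|$ gives
$$W_{n_0}\ge a_{n_0-1}^{1/10}\langle v\rangle^{-4}e^{-|v|-2}.$$
So $[f_*]=o(1)W_{n_0}$.

*The source $G_{\rm far}$.* This is covered by Lemma 9.

*The source $(1-\eta_n)G(H_n,H_n,H_n)$.* It is supported where $N-1\le\Theta\le3N$. There $A_n/W_n\le\theta_n^{-1}$, by (W2). By (5.8) and Lemma 7(a), it contributes at most $Ce^{-N}\theta_n^{-1}=o(1)$.

*The permutations of $G(g_n,H_n,H_n)$.* These are bounded by terms of the form
$$\int\widehat H(v_i)\widehat H(v_j)W_n(v_l)\,d\mu_v ,$$
with all functions evaluated at the same $(t,x)$. By (W2), $\Pi_n(y_l)\le e^2\Pi_n(y)$. We compare $W_n(v_l)$ with $W_n(v)$ in three cases.

1. *The inputs $v_i,v_j$ lie in the same beam.* Then $|v-v_l|=|v_i-v_j|\le CNR_nw$, so $W_n(v_l)\le CW_n(v)$. By Lemma 7(b), the contribution is at most $CK^{-1/2}$.

2. *They lie in different beams, and the line is not slow.* Subadditivity gives $\Xi_t(v)\le\Xi_t(v_l)+n^{3/2}/5+1$. Hence
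$$W_n(v_l)\le CR_n^4w^{-1/5-1/50}W_n(v)\le w^{-1/4}W_n(v).$$
By Lemma 7(c), the contribution is at most $Cw^{2/5-1/4}$.

3. *They lie in different beams, and the line is slow.* By Lemma 7(d), $v_l=v_1$, and this velocity is within distance $1$ of $z_n'$. So (5.1) gives $\Xi_t(v_1)\ge\Xi_t(v)-2$. Moreover, $\kappa_n(v_1)=1$ and $\kappa_n(v)\ge w^{-1/50}$. Hence $W_n(v_1)\le CR_n^4w^{1/50}W_n(v)$. By Lemma 7(c), the contribution is at most $CK^4R_n^4w^{1/50}$.

All these contributions are $o(1)$, so $[g_n^*]\le W_n$. ∎

## 6. Proofs of the main results

### Proof of Theorem 1

**Existence.** Let $\mathcal K$ be the closure of $\mathcal K_0$ under locally uniform convergence of each component. It is a nonempty closed convex subset of a Fréchet space.

The bounds on the functions themselves persist on $\mathcal K$. By (2.1) and dominated convergence, (5.4) defines a continuous map on $\mathcal K$. Each component of the image of $\mathcal K_0$ is uniformly bounded and uniformly Lipschitz in $(t,y,v)$, by Proposition 8 and (5.4).

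By the Arzelà–Ascoli theorem, the map therefore sends $\mathcal K$ into a compact subset of $\mathcal K$. The Schauder–Tychonoff theorem gives a fixed point. The corresponding $f$ solves (1.1) on $[t_0,0)$. The estimates (5.6), read as Lipschitz bounds, and (5.7) pass to the fixed point.

**The datum.** At the fixed point,
$$f_0:=f(t_0)=f_*+\sum_{j\ge n_0}F_j\,e^{-\widetilde\Psi_j}\ \ge\ f_* .$$
For $j\ge n_0+3$, (5.7) gives $\widetilde\Psi_j\ge S_{j-3}-1$ on the support of $F_j$. By (5.6), $|\nabla^d\widetilde\Psi_j|\le C_d(w_j\lambda_j)^{-d}$ for $d\ge1$. With (4.1), this yields
$$\big|\nabla^d\big(F_je^{-\widetilde\Psi_j}\big)\big|\le\exp\big(C_dj^{5/2}-(j-3)^{13/5}\big).$$
The $j$th term is supported where $|(y,v)|\le CR_j\le C(1.1)^j$. Hence $f_0$ is Schwartz. By Lemma 4, $f$ is the unique solution with this datum, and it is nonnegative and Schwartz for $t<0$.

The $j$th term is at most $3A_j$, and its support has measure at most $\tau_j^3$. Its weighted $L^r$ norm is therefore at most $\tau_j^{3/r-1/2-o(1)}$. For $r<6$, the sum of these norms tends to zero as $n_0\to\infty$. So does the lifespan $T=\sigma_{n_0}$.

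**Blow-up.** From now on $o(1)$ refers to the limit $t\uparrow0$. For $t\in I_n$ we have $|t|=\tau_n^{1+o(1)}$ and $w_{n+3}=\tau_n^{o(1)}$. So (4.1), (4.3) and (5.3) give
$$
f(t,x,v)\le|t|^{-1/2-o(1)}\langle v\rangle^{-4}. \tag{6.1}
$$

On the set $\{F_n^p=A_n\}$ we have $f\ge A_n/2$, because $B_j\ge0$, $H_n$ is admissible and $W_n\ll A_n$. This set has phase-space measure at least $w_n^9\tau_n^3$. It lies above the ball $|x|\le CR_n\sigma_n=|t|^{1-o(1)}$.

Hence the mean of $\rho$ over that ball is at least $|t|^{-1/2+o(1)}$. Likewise,
$$\|f(t)\|_{L^{r'}}\ge|t|^{3/r'-1/2+o(1)}\qquad(1\le r'\le\infty).$$
Together with (6.1), this proves part 1.

**Boundedness away from the origin.** Fix $\delta>0$. Where $|y|\ge\delta$, we have $\Pi_n\le C_\delta a_{n-1}^{-9/10}$, and $f=g_n$ for large $n$. So there
$$f\le C_\delta|t|^{-1/10}\langle v\rangle^{-4}.$$
Where $|tv|\ge\delta$, (6.1) gives
$$
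f\le C_\delta\langle v\rangle^{-17/5}. \tag{6.2}
$$
If $|x|\ge2\delta$, then for every $v$ one of these two bounds applies. By Lemma 3 and (2.2), it follows that
$$|\mathcal C[f]|\le C_\delta|t|^{-3/10}\langle v\rangle^{-17/5}\qquad(|x|\ge2\delta).$$

Now let $|x|\ge3\delta$ and $|tv|<\delta$. Follow the line back to the time $\max(t_0,-\delta/|v|)$, at which (6.2) holds. This segment stays in $|x|\ge2\delta$, and $|t|^{-3/10}$ is integrable. So (6.2) holds throughout $|x|\ge3\delta$. Since $17/5>3$, part 2 follows.

Shifting time by $T$ completes the proof. ∎

### Proof of Corollary 2

The symmetry $f\mapsto\lambda^{1/2}f(\lambda t,\lambda x,v)$ lets us normalize the solution of Theorem 1 to have mass one. Then $(f^{\otimes k})_k$ solves the hierarchy on $[0,T)$.

The $k$th equation of the hierarchy has $k$ collision terms, each acting on $f^{(k+2)}$. A mild $\mu$-solution in the sense of [3] satisfies
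$$|f^{(k)}|\le Ce^{-\mu k}\prod_{i\le k}\langle y_i\rangle^{-p}\langle v_i\rangle^{-q};$$
the scale parameters $\alpha,\beta$ of [3] only change $\mu$. By Lemma 3 and (2.2), applied to the product weight, each collision term has norm at most some constant $C_0$ between these weighted spaces.

Iterating Duhamel's formula $n$ times bounds the difference of two solutions with the same datum by
$$Ce^{-\mu(k+2n)}\,k(k+2)\cdots(k+2n-2)\,\frac{(C_0t)^n}{n!}.$$
This tends to zero as $n\to\infty$ if $2C_0t<e^{2\mu}$. Repeating the argument on consecutive intervals gives uniqueness for every $\mu\in\mathbb R$.

A mild solution on $[0,T]$ would therefore equal $(f^{\otimes k})_k$ on each $[0,T']$ with $T'<T$, after decreasing $\mu$ if necessary. Its first component is bounded on $[0,T]$, which contradicts Theorem 1. ∎

## References

1. I. Ampatzoglou, *Global well-posedness and stability of the inhomogeneous kinetic wave equation near vacuum*, Kinet. Relat. Models (2024); arXiv:2207.08315.
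2. I. Ampatzoglou, T. Léger, *Global existence of strong solutions to the inhomogeneous kinetic wave equation*, arXiv:2408.05818.
3. I. Ampatzoglou, J. K. Miller, N. Pavlović, M. Tasković, *Inhomogeneous wave kinetic equation and its hierarchy in polynomially weighted $L^\infty$ spaces*, arXiv:2405.03984.
4. J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol, J. Yang, *Finite time singularities in the Landau equation with very hard potentials*, arXiv:2602.05981.
5. J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Transfer of energy to high frequencies in the cubic defocusing nonlinear Schrödinger equation*, Invent. Math. 181 (2010).
6. D. Córdoba, L. Martínez-Zoroa, *Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,1/2-\epsilon}\cap L^2$ force*, arXiv:2309.08495.
7. M. Escobedo, J. J. L. Velázquez, *Finite time blow-up and condensation for the bosonic Nordheim equation*, Invent. Math. 200 (2015).
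8. M. Escobedo, J. J. L. Velázquez, *On the theory of weak turbulence for the nonlinear Schrödinger equation*, Mem. Amer. Math. Soc. 238 (2015).
9. P. Germain, A. D. Ionescu, M.-B. Tran, *Optimal local well-posedness theory for the kinetic wave equation*, J. Funct. Anal. 279 (2020).
10. N. Jiang, F. Shao, D. Wei, Z. Zhang, K. Zhou, *On blow-up for the cut-off Boltzmann equation with very hard potentials*, arXiv:2611.02970.
11. M. Procesi, C. Procesi, *A normal form for the Schrödinger equation with analytic non-linearities*, Comm. Math. Phys. 312 (2012).
12. G. Staffilani, M.-B. Tran, *Condensation and non-condensation times for 4-wave kinetic equations*, arXiv:2407.18533.
13. D. Turnbull et al., *Raman amplification with a flying focus*, Phys. Rev. Lett. 120 (2018).
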